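\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ddt}{\frac{d}{dt}}

\title{Small-time global approximate controllability of the compressible Navier--Stokes equations with no-slip walls by a localized force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a viscous isentropic gas in a bounded 2D or 3D container, with the no-slip condition on the whole boundary. The only control is a force supported in an arbitrarily small open set. We prove that, in any positive time, any smooth compatible state can be driven arbitrarily close to any state of the same mass, along a smooth solution with positive density. This answers the compressible version of the approximate controllability question of J.-L.~Lions. In the proof, an unwanted force is compensated only through finitely many of its moments, and viscosity makes the residue negligible. The moments are prepared through thin channels of very low density, which the control drives into the gas.
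\end{abstract}

\section{Introduction}

\subsection{Description of the fluid system}

Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a connected bounded open set with smooth boundary, and let $\omega\subset\Omega$ be a nonempty open set. The density $\rho$ and the velocity $u$ of a gas filling $\Omega$ obey
\begin{equation}\label{ns}
\left\{
\begin{aligned}
\partial_t\rho+\dv(\rho u)&=0&&\text{in }\Omega,\\
\rho(\partial_tu+u\cdot\nabla u)+\nabla p(\rho)+Au&=F&&\text{in }\Omega,\\
u&=0&&\text{on }\partial\Omega,
\end{aligned}
\right.
\end{equation}
where
\[
Au:=-\mu\Delta u-(\lambda+\mu)\nabla\dv u,\qquad p(\rho):=c_p\rho^\gamma .
\]
The constants satisfy $\mu>0$, $\nu:=\lambda+2\mu>0$, $c_p>0$ and $\gamma>1$. The control is the force $F$, which must be supported in $\omega$. No gas is injected or removed, so the total mass is conserved.

A state $(\rho_0,u_0)\in C^\infty(\bar\Omega)$ with $\rho_0>0$ on $\bar\Omega$ is called \emph{compatible} if all the derivatives $\partial_t^ku|_{t=0}$, $k\ge0$, computed formally from \eqref{ns} with $F=0$, vanish on $\partial\Omega$. This condition is necessary for a smooth solution to exist. It holds for instance when $\rho_0$ is constant and $u_0$ vanishes near $\partial\Omega$.

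\subsection{Controllability problem and main results}

We fix a time $T>0$ and an exponent $s\in[4,\infty)$, and we write $|\cdot|_s$ for the norm of $L^s(\Omega)$. Neither the initial state nor the target is assumed to be close to an equilibrium.

\begin{theorem}\label{th1}
Let $(\rho_0,u_0)$ be a compatible state. Let $\rho_1\in L^s(\Omega)$ and $u_1\in W^{1,4}_0(\Omega)$, with $\rho_1\ge0$ and $\int\rho_1=\int\rho_0$. For every $\varepsilon>0$ there exist a smooth force $F$ supported in $[0,T]\times\omega$ and a solution $(\rho,u)\in C^\infty([0,T]\times\bar\Omega)$ of \eqref{ns}, with $\rho>0$ and initial state $(\rho_0,u_0)$, such that
\[
|\rho(T)-\rho_1|_s+\|u(T)-u_1\|_{W^{1,4}}\le\varepsilon .
\]
\end{theorem}

We deduce this from a stronger statement: a localized force can imitate any force acting on the whole container. For $U=(\rho,u)$ and $\bar U=(\bar\rho,\bar u)$, set
\[
\dd(U,\bar U):=\sup_{0\le t\le T}\big(|\rho-\bar\rho|_s+|\rho u-\bar\rho\bar u|_s\big)+\|u(T)-\bar u(T)\|_{W^{1,4}} .
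\]

\begin{theorem}\label{th2}
Let $\bar U$ be a smooth solution of \eqref{ns} on $[0,T]$ with positive density. Assume that its force is supported in $\omega$ for $t$ near $0$ and near $T$, and is arbitrary at other times. For every $\varepsilon>0$ there exists a smooth solution $U$ with positive density and the same initial state, whose force is supported in $[0,T]\times\omega$, such that $\dd(U,\bar U)\le\varepsilon$.
\end{theorem}

\begin{remark}
Global existence of smooth solutions is not known for large data, and in $\R^3$ it fails for some values of $\gamma$ \cite{MRRS}. Theorem~\ref{th1} contains the assertion that a force supported in $\omega$ can prevent any singularity on $[0,T]$.
\end{remark}

\begin{remark}
Both theorems are approximate, and we do not prove exact controllability. We obtain no bound on the size of the control. At intermediate times the velocity may be very large on thin sets of very low density, which is why $\dd$ involves the momentum.
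\end{remark}

\subsection{An open problem as a motivation}

J.-L.~Lions \cite{Li} asked whether a viscous incompressible fluid which adheres to the walls can be steered close to any state by a force acting on a small region. We answer the same question for a gas.

The compressible question has its own difficulty. For incompressible fluids, global results rely on the pressure, which acts instantly at a distance and creates fast potential flows. In a gas, the pressure is a function of the density and sound travels at finite speed, so these flows are not available. Koike, Sueur and Vergara-Hermosilla \cite{KSV} observe that, perhaps for this reason, the known controllability results for \eqref{ns} are all local, and they propose the search for global ones as a direction of research.

\subsection{Known results and related works}

\subsubsection{Local results}

In 1D, local exact controllability was obtained by Amosova \cite{Am}, by Ervedoza, Glass, Guerrero and Puel \cite{EGGP}, and by Ervedoza and Savel \cite{ES}. In 2D and 3D, Ervedoza, Glass and Guerrero \cite{EGG} reach a constant state with nonzero velocity from nearby data. Their controls act on the whole boundary, and the time must allow the reference flow to cross the domain. Molina \cite{Mo} treats heat-conducting gases, and Tao \cite{Ta} treats compressible magnetohydrodynamics. The system linearized at rest is not null controllable by a localized control \cite{CRR,Mai}. The article \cite{KSV} proves a local Lagrangian result in 1D.

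\subsubsection{Global results}

Nersisyan \cite{Ne} controls the compressible Euler system on the torus by finite-dimensional forces, which act everywhere. For incompressible viscous fluids, global results with localized controls go back to Coron \cite{Co} and to Coron and Fursikov \cite{CF}. Coron, Marbach and Sueur \cite{CMS} obtain small-time global exact controllability under Navier boundary conditions. We know of no published global result for \eqref{ns} with a localized force.

\subsubsection{The well-prepared dissipation method}

This method was introduced in \cite{Mar} and developed in \cite{CMS}. There, a boundary layer cannot be driven to zero. Instead, a fast auxiliary flow carries the action of the control along the wall, finitely many moments of the layer are made to vanish, and viscosity then dissipates it.

Vanishing moments also appear in our proof, for another residue, the part of the force which lies outside $\omega$. The decay that we gain from vanishing moments takes place in space rather than in time. The strategy has three steps.
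\begin{enumerate}
\item \textbf{Transport.} We open a vacuum bubble in $\omega$. A fine array of thin rods leaves it and moves quickly through the gas. Each rod is a source of volume which repels the gas, so it stays in a vacuum region connected to $\omega$.
\item \textbf{Cancellation of the mean.} The rods exert a force with the same mean, in each cell of the array, as the force to be imitated. The difference has little effect on the gas.
\item \textbf{Cancellation of higher moments.} A force in the vacuum can be replaced by a nearby force with the same first $N$ moments, up to an error which tends to zero as $N\to\infty$. In this way we move the forces of the rods into $\omega$.
\end{enumerate}
At the end, the vacuum is replaced by a small positive density.

Several tools come from elsewhere. Step 3 is the pole-shifting proof of the Runge property, known for elliptic operators since Lax and Malgrange \cite{La,Mal} and used in fluid control by Glass and Horsin \cite{GH}. Step 2 is inspired by homogenization with small obstacles \cite{Al}, and the flow past a rod is Rankine's half-body flow. Our estimates use Hoff's material derivative method \cite{Ho}, the commutator argument of P.-L.~Lions and Desjardins \cite{PL,De}, and the splitting of the velocity used by Sun, Wang and Zhang \cite{SWZ}.

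\subsection{Plan of the paper}

\begin{itemize}
\item Section~\ref{s2} states a perturbation result and treats forces which act in the vacuum.
\item Section~\ref{s3} constructs the array of rods.
\item Section~\ref{s4} estimates the remainder and proves the perturbation result.
\item Section~\ref{s5} proves Theorems~\ref{th1} and~\ref{th2}.
\item Appendix~\ref{app} contains the regularity estimates.
\end{itemize}

\section{A special case with no inertia: forces in the vacuum}\label{s2}

\subsection{Flows and classical facts}

We write $D:=\partial_t+u\cdot\nabla$, and $a\lesssim b$ for $a\le Cb$. The exponent $q:=9/5$ is fixed throughout.

\begin{definition}
A \emph{flow} is a pair $U=(\rho,u)\in C^\infty([0,T]\times\bar\Omega)$ solving the continuity equation, with $u=0$ and $\rho>0$ on $\partial\Omega$, $\rho\ge0$ in $\Omega$, and $\rho(0)^\beta$ smooth for every $\beta>0$. Its \emph{force} and its \emph{vacuum} are
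\[
F[U]:=\rho Du+\nabla p(\rho)+Au,\qquad O(t):=\Omega\setminus\supp\rho(t).
\]
\end{definition}

The pressure $P=p(\rho)$ of a flow solves $DP=-\gamma P\dv u$, so it is smooth. The set $O(t)$ is the image of $O(0)$ by the particle map. In particular it is connected if $O(0)$ is.

\begin{lemma}\label{floor}
Let $U$ be a flow and let $\varrho>0$ be smooth on $\bar\Omega$. Let $\rho_\kappa$ solve the continuity equation with velocity $u$ and initial value $(1-\kappa)\rho(0)+\kappa\varrho$. Then $(\rho_\kappa,p(\rho_\kappa))\to(\rho,p(\rho))$ in $C^\infty$ as $\kappa\to0^+$.
\end{lemma}

\begin{proof}
For every $n\geq k$, $\rho(0)$ is the $n$-th power of a smooth function, so $|\nabla^k\rho(0)|\lesssim\rho(0)^{1-k/n}$. Hence each derivative of $f:=\rho_\kappa(0)$ is $O(f^{1-\epsilon})$ for every $\epsilon\in(0,1)$, uniformly in $\kappa$. By the chain rule $f^\gamma$ is bounded in $C^\infty$, and therefore converges in $C^\infty$. The two linear transport equations propagate the convergence.
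\end{proof}

We use the following classical facts. Here $A^{-1}$ is taken with the Dirichlet condition.
\begin{itemize}
\item The operator $A$ is coercive on $H^1_0$. For $1<m<\infty$ and $k\ge-1$, $A^{-1}$ is bounded from $W^{k,m}$ to $W^{k+2,m}\cap W^{1,m}_0$, and the corresponding local estimates hold \cite{ADN}. By duality, if $H$ is a vector field vanishing on $\partial\Omega$,
\begin{equation}\label{dual}
|A^{-1}\nabla\dv H|_q\lesssim|H|_q .
\end{equation}
\item One has $\|\nabla A^{-1}\nabla P\|_{BMO(\Omega)}\lesssim|P|_\infty$ \cite{Ac,SWZ}. Thus the mean of $|\nabla A^{-1}\nabla P|$ over $\Omega\cap B(x,r)$ is at most $C|P|_\infty\log(e/r)$, for $x\in\Omega$ and $r\le1$.
\item For a smooth force and a smooth state with positive density which satisfy the compatibility conditions of all orders, \eqref{ns} has a unique smooth solution for a short time (see \cite{MN,Va} for the local theory).
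\item A smooth function of zero mean is the divergence of a smooth field vanishing on $\partial\Omega$. On a ball, Bogovski\u{\i}'s linear operator $\mathcal B$ solves $\dv\mathcal B\sigma=\sigma$ for $\sigma$ of zero mean. It preserves $C_c^\infty$ and is bounded on $L^s$ \cite{Ga}.
\end{itemize}

\subsection{A perturbation result}

The next statement allows us to add to a flow a profile $b$ which is small in an integral norm but not in $L^\infty$. We set $If(x):=\int_\Omega|f(y)|\,|x-y|^{1-d}dy$.

Let $\bar U$ be a flow and let $K\ge1$ and $\delta>0$. Assume that on the collar $\mathcal C:=\{\dist(\cdot,\partial\Omega)\le\delta\}$ the distance to $\partial\Omega$ is smooth and $\bar\rho\ge1/K$. We consider smooth vector fields $b$ and $g$, which vanish for $t\le t_0$ for some $t_0>0$, and which satisfy at all times:
\begin{itemize}
\item[(H1)] on $\mathcal C$, $b=0$ and $|g|+|\partial_tg|\le K$;
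\item[(H2)] $\|b\|_{W^{1,q}}+|\partial_tb|_q+|g|_q+\|\partial_tg\|_{W^{-1,q}}\le\eta$;
\item[(H3)] $|b|_\infty+|I(\partial_tb)|_\infty+|I(\nabla b)|_\infty+|Ig|_\infty\le K$ and $|\nabla b|_\infty\le\eta^{-K}$;
\item[(H4)] $\int(\dv b)_-(t,x(t))\,dt\le1$ along every $C^1$ curve such that $|\dot x-(\bar u+b)(t,x)|\le1$.
\end{itemize}

\begin{proposition}\label{pert}
There exist $\eta_0,C>0$, depending on $\bar U,b,g$ only through $K$, $\delta$ and bounds on the derivatives of $\bar\rho$, $p(\bar\rho)$ and $\bar u$, with the following property. If $\eta\le\eta_0$, there exists a flow $U=(\rho,\bar u+b+w)$, equal to $\bar U$ for $t\le t_0$, such that
\begin{equation}\label{concl}
F[U]=F[\bar U]+Ab+g,\qquad\rho\le C,\qquad|\rho-\bar\rho|_4+\|w\|_{W^{1,4}}\le C\eta^{1/4}.
\end{equation}
If $\bar\rho>0$, then $\rho>0$.
\end{proposition}

The proof is given in Section~\ref{s4}. If $b(T)=0$, interpolation shows that $\dd(U,\bar U)\to0$ as $\eta\to0$. Moreover $W^{1,4}\subset L^\infty$, so a particle of $U$ stays within $O(\eta^{1/4})$ of the corresponding particle of $\bar U$ as long as it does not meet the support of $b$.

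\subsection{Preparation of vanishing moments}

\begin{lemma}\label{runge}
Let $O\subset\Omega$ be a connected open set which meets $\omega$. Every $f\in C_c^\infty(O)$ is a limit in $C^\infty(\bar\Omega)$ of fields $f'+A\zeta$, with $f'\in C_c^\infty(O\cap\omega)$ and $\zeta\in C_c^\infty(O)$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the closed vector space of these limits. Let $O'$ be the set of points of $O$ having a neighborhood $N$ with $C_c^\infty(N)\subset\mathcal G$. It is open and contains $O\cap\omega$. By connectedness and a partition of unity, it suffices to show that $O'$ is closed in $O$.

Let $E$ be the fundamental matrix of $A$ in $\R^d$. It is analytic outside the origin, and homogeneous up to a logarithm. Hence there is $L>1$ such that, for every $r>0$, the Taylor series of $y\mapsto E(x-y)$ at $0$ converges for $|y|\le r$ and $Lr\le|x|\le2Lr$, uniformly together with its $x$-derivatives.

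Let $x_0\in O$ be in the closure of $O'$. Choose $r>0$ and $x_1\in O'$ with $|x_0-x_1|<r$ and $\bar B(x_1,2Lr)\subset O$. Given $f\in C_c^\infty(B(x_1,r))$, let $f_N$ be the combination of derivatives of order at most $N$ of the Dirac mass at $x_1$ such that
\[
\int(y-x_1)^\beta(f-f_N)(y)\,dy=0\qquad\text{for }|\beta|\le N .
\]
Then $E*(f-f_N)$ is a Taylor remainder. It tends to $0$ in $C^\infty$ on the annulus $Lr\le|x-x_1|\le2Lr$. This remains true if we mollify $f_N$ at a small enough scale, and then $f_N\in\mathcal G$ because $x_1\in O'$.

Let $\chi\in C_c^\infty(B(x_1,2Lr))$ be equal to $1$ on $B(x_1,Lr)$, and let $\zeta_N:=\chi\,E*(f-f_N)$. Then $f-f_N-A\zeta_N\to0$ in $C^\infty$. Thus $f\in\mathcal G$, and $x_0\in O'$.
\end{proof}

\begin{proposition}\label{transfer}
Let $U$ be a flow with connected vacuum, and let $t_*\in(0,T)$. Let $f$ be smooth, with compact support in $\mathcal O:=\{t_*<t<T,\ x\in O(t)\}$. Assume that $O(t)$ meets $\omega$ for every $t$ in the time support of $f$. Then for every $\varepsilon>0$ there is a flow $U'$, equal to $U$ for $t\le t_*$, such that $\dd(U',U)\le\varepsilon$ and $F[U']-F[U]+f$ is supported in $\omega$.
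\end{proposition}

\begin{proof}
By compactness and a partition of unity in time, $f$ is a finite sum of fields in $C_c^\infty(J_i\times O_i)$. Here $J_i$ is an open interval, $O_i$ is open, connected and meets $\omega$, and $Q:=\bigcup\bar J_i\times\bar O_i$ is a compact subset of $\mathcal O$. We approximate each field by sums of tensor products and apply Lemma~\ref{runge}. This gives $f'$ supported in $Q\cap([0,T]\times\omega)$ and $\zeta$ supported in $Q$ such that
\[
g:=f'+A\zeta-f
\]
is as small as we wish in $C^\infty$.

Proposition~\ref{pert} with $b=0$ gives a flow $(\rho',u')$ close to $U$, with force $F[U]+g$. Its particles are uniformly close to those of $U$. Since $Q$ does not depend on $g$, we have $Q\cap\supp\rho'=\emptyset$ when $g$ is small. Hence $U':=(\rho',u'-\zeta)$ is a flow, with the same density, momentum and final velocity as $(\rho',u')$. Its force is $F[U]+g-A\zeta=F[U]-f+f'$.
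\end{proof}

\section{The array of rods and the cancellation of the mean}\label{s3}

We now remove a force which acts on the gas itself. We fix the following data:
\begin{itemize}
\item an interval $[t_1,t_2]\subset(0,T)$ and a closed ball $B\subset\omega$;
\item two distinct interior points $x_a,x_b$ of $B$;
\item a connected open set $\Sigma\ni x_a$, relatively compact in $\Omega\setminus\{x_b\}$;
\item a length $\ell>0$ such that $20\ell$ is smaller than $\dist(\Sigma,\partial\Omega\cup\{x_b\})$ and $\dist(\{x_a,x_b\},\partial B)$.
\end{itemize}
We call a flow \emph{prepared} if its vacuum is connected and contains $B$ for all $t\in[t_1,t_2]$.

\begin{proposition}\label{rods}
Let $\bar U$ be a prepared flow, $\iota$ a unit vector and $x_*\in\Sigma$. Let $\alpha\ge0$ belong to $C_c^\infty((t_2,T)\times B(x_*,\ell))$. For every $\varepsilon>0$ there is a prepared flow $U$, equal to $\bar U$ for $t\le t_1$, such that $\dd(U,\bar U)\le\varepsilon$ and $F[U]-F[\bar U]+\alpha\iota$ is supported in $\omega$.
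\end{proposition}

The rest of this section proves this statement. We choose axes in which $\iota=-\ee_1$, and we write $x'=(x_1,x_2)$. The small parameter is the spacing $h$ of the rods, and their radius is
\[
r:=h^{20}.
\]
Constants in this section may depend on all the data, but not on $h$. We denote by $\phi_r$ a radial nonnegative mollifier supported in the ball of radius $r/2$, in dimension $2$ or $d$ according to the context.

\subsection{Motion of the rods}

Choose $t_3<T$ such that the time support of $\alpha$ lies in $(t_2,t_3)$. Let $X(t)$ be a smooth path in $\Sigma$. It equals $x_a$ outside a compact subset of $(t_2,t_3)$, and it equals $x_*$ near the time support of $\alpha$. Set
\[
V:=2(\sup|\bar u|+2).
\]
Let $\varsigma_0$ be a smooth periodic function with $|\varsigma_0|\le\ell$ and $\dot\varsigma_0=V$ on an interval covering two thirds of a period. Let $\varsigma_1$ be its translate by half a period. For $k\in\{0,1\}$ we set
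\[
X_k(t):=X(t)+\beta(t)\varsigma_k(t)\ee_1,
\]
where the cutoff $\beta\in[0,1]$ equals $1$ near the time support of $\alpha$ and is supported where $X=x_*$.

A \emph{stroke} of $X_k$ is a maximal time interval on which $\dot X_k=V\ee_1$. The interiors of the strokes of $X_0$ and $X_1$ cover the time support of $\alpha$. A partition of unity in time gives $\alpha=\alpha_0+\alpha_1$, where $\alpha_k\ge0$ is supported in strokes of $X_k$.

Let $R:=\{0\}$ if $d=2$, and $R:=\{(0,0)\}\times[-2\ell,2\ell]$ if $d=3$. Let $\Lambda_k:=h\Z\times h(\Z+k/2)$. The \emph{rods} of family $k$ are the sets
\[
X_k(t)+j+R,\qquad j\in\Lambda_k\cap[-3\ell,3\ell]^2 .
\]
We add one \emph{parked} rod $x_b+R$, which will keep the vacuum in contact with $\omega$. The two families slide along different lanes, so distinct rods are always at least $h/2$ apart. All rods stay at a fixed distance from $\partial\Omega$. They lie in the interior of $B$ for $t$ outside a compact subset of $(t_2,t_3)$.

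\subsection{Definition of the profiles}

\paragraph{The sources.}
Let $\mathcal K:=\phi_r*(x/|x|^d)$. This is a gradient field. It is a nonnegative multiple of $x$, and it equals $x/|x|^d$ for $|x|\ge r/2$. Define
\[
S(x):=r\int_R\mathcal K(x-y)\,dy,
\]
which means $S=r\mathcal K$ if $d=2$. Then
\[
|\nabla^nS|\lesssim r\,(r+\dist(x,R))^{-1-n},\qquad\dv S\ge0,
\]
and $AS=-\nu\nabla\dv S$ is supported within distance $r/2$ of $R$. The component $S\cdot\ee_1$ has the sign of $x_1$.

Suppose that $\dist(x,R)=r$, and let $\mathbf n$ be the gradient of this distance. By convexity, $\mathbf n\cdot(x-y)\ge r$ for all $y\in R$. When $d=3$, a piece of $R$ of length $r$ lies within $2r$ of $x$. In both dimensions we get
\begin{equation}\label{outflow}
S\cdot\mathbf n\ge1/8\qquad\text{on }\{\dist(x,R)=r\}.
\end{equation}

Let $\chi_h\in[0,1]$ be equal to $1$ within $h/10$ of $R$ and supported within $h/5$ of $R$, with $|\nabla^n\chi_h|\lesssim h^{-n}$. Let $\theta\in C_c^\infty(t_1,T)$ be nonnegative and equal to $1$ on $[t_2,t_3]$. With $c:=8(V+\max_k\sup|\dot X_k|)$, we set
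\[
b^{\rm s}:=c\,\theta(t)\sum(\chi_hS)(x-y(t)),\qquad g^{\rm s}:=-c\,\theta(t)\sum([A,\chi_h]S)(x-y(t)).
\]
The sums run over the centers $y(t)$ of all the rods, and their terms have disjoint supports. The field $Ab^{\rm s}+g^{\rm s}$ is supported within $r/2$ of the rods. Moreover $|g^{\rm s}|\lesssim r/h^3$ and $\dv b^{\rm s}\ge-Cr/h^2$.

\paragraph{The corrector of the force.}
On $\R^2$, consider the periodic function
\[
\Theta_k:=h^2\sum_{j\in\Lambda_k}\phi_r(\cdot-j)-1 .
\]
It has zero mean on each cell. Hence there are periodic solutions of zero mean to $AZ_k=\Theta_k\ee_1$ and $-\Delta\Gamma_k=\Theta_k$, and they satisfy $\nu\dv Z_k=\partial_1\Gamma_k$.

Let $\xi$ be the position relative to the nearest point of $\Lambda_k$. The Green functions of the unit two-dimensional torus have logarithmic singularities. After rescaling, this gives
\begin{equation}\label{green}
|Z_k|\lesssim h^2\log\frac1r,\qquad|\nabla Z_k|\lesssim\frac{h^2}{r+|\xi|},\qquad
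\partial_1\Gamma_k=-\frac{h^2}{2\pi}\,\frac{\xi_1}{|\xi|^2}\int_{|y|<|\xi|}\phi_r+O(h).
\end{equation}
From now on these functions are evaluated at $x'-X_k(t)'$, and $Z_k$ has zero third component if $d=3$. We set
\[
b^{\rm f}:=-\sum_k\alpha_kZ_k,\qquad g^{\rm f}:=\sum_k[A,\alpha_k]Z_k .
\]
Then
\[
-\alpha\ee_1+Ab^{\rm f}+g^{\rm f}=-\sum_k\alpha_k(1+\Theta_k)\ee_1 .
\]
The rods of family $k$ extend beyond the support of $\alpha_k$, so the right-hand side is supported within $r/2$ of the rods. With $b:=b^{\rm s}+b^{\rm f}$ and $g:=g^{\rm s}+g^{\rm f}$, we conclude that
\begin{equation}\label{core}
f_0:=\alpha\iota+Ab+g\quad\text{is supported within }r/2\text{ of the rods.}
\end{equation}

\subsection{Size of the profiles}

We check (H1)--(H4) with $\eta=Ch$ and with $K,\delta$ independent of $h$. Condition (H1) holds because $b$ and $g$ vanish near $\partial\Omega$.

Consider the two moving lattices, and a third lattice of spacing $h$ which contains the projection of the parked rod. Let $\mm(t,x)$ be the sum, over these three lattices, of
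\[
\frac{r}{(r+|\xi|)^2}+\frac{h^2}{r+|\xi|}.
\]
Since $\mm\gtrsim h$, the preceding bounds give $|b|_\infty\lesssim1$ and
\[
|b|+|\nabla b|+|\partial_tb|+|g|\lesssim\mm .
\]
Moreover $\partial_tg=g_1+\dv g_2$ with $|g_1|+|g_2|\lesssim\mm$, because the singular factors in $g$ are only translated in time.

Integrating over $O(h^{-2})$ cells gives
\[
|\mm|_q^q\lesssim h^{-2}r^{2-q}+h^q=h^2+h^q,
\]
which proves (H2). Next, after integration in $y_3$ if $d=3$, we have $I\mm(x)\lesssim\int\mm(y')|x'-y'|^{-1}dy'$. By rearrangement, the cells within distance $3h$ of $x'$ contribute at most
\[
C\int_0^{Ch}\Big(\frac r{(r+\varrho)^2}+\frac{h^2}{r+\varrho}\Big)d\varrho\lesssim1 .
\]
The other cells contribute $O(h)$, since the mean of $\mm$ on a cell is $O(h)$. Together with $|\nabla b|_\infty\lesssim h^{-20}$, this proves (H3).

Condition (H4) is the reason why the rods move against the force. By \eqref{green} and $\alpha_k\ge0$, the gas is dilated in front of a rod and compressed only behind it:
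\begin{equation}\label{rear}
(\dv b)_-\lesssim h+\sum_k\alpha_k\,\mathbf 1_{\{|\xi|\le h/10,\ \xi_1\le0\}}\frac{h^2}{r+|\xi_1|}.
\end{equation}
In the $k$-th term, $\xi$ refers to the lattice of family $k$.

Fix $k$ and a curve as in (H4). Call \emph{visit} a maximal time interval, inside a stroke of $X_k$, during which the curve stays in $B(x_*,2\ell)$ and in a given cylinder $|\xi|<h/5$. The speeds are bounded independently of $h$. A visit which contributes to the $k$-th term of \eqref{rear} therefore lasts at least $h/C$, unless it begins with a stroke or with the curve. So there are $O(1/h)$ such visits.

During a visit, only one rod can contribute to $b^{\rm s}$, and $b^{\rm s}\cdot\ee_1\le0$ wherever $\xi_1\le0$. Since $|b^{\rm f}|\le1$ for small $h$, we obtain
\[
\dot\xi_1\le-V+\sup|\bar u|+2=-V/2\qquad\text{whenever }\xi_1\le0 .
\]
The rear half of the cylinder is thus crossed at most once per visit, and the visit contributes $O(h^2\log(1/r))$. The integral in (H4) is $O(h\log(1/h))$, as required.

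\subsection{Staying in the vacuum}

Proposition~\ref{pert} now gives a flow $U$ such that $\dd(U,\bar U)\to0$ as $h\to0$. By \eqref{core},
\[
F[U]=F[\bar U]-\alpha\iota+f_0 .
\]
For $t\le t_2$, $b$ is supported in $[t_1,t_2]\times B$, which the gas of $\bar U$ avoids by a fixed distance. For small $h$ the gas of $U$ therefore avoids it too, and $U$ is prepared. In particular, at time $t_2$ the gas is at distance more than $r$ from every rod.

For $t\in[t_2,t_3]$, consider a particle at distance exactly $r$ from a rod. By \eqref{outflow}, this distance increases at a rate at least
\[
c/8-\max_k|\dot X_k|-|\bar u|-|b^{\rm f}|-|w|>0 .
\]
Hence the closed $r$-neighborhoods of the rods remain in the vacuum on $[t_2,t_3]$. Thanks to the parked rod, the vacuum meets $\omega$ at these times.

Let $\tilde\theta\in C_c^\infty(t_2,t_3)$ be equal to $1$ whenever the moving rods are away from their initial position. Then $(1-\tilde\theta)f_0$ is supported in $\omega$, and $f:=\tilde\theta f_0$ satisfies the assumptions of Proposition~\ref{transfer} with $t_*=t_2$. That proposition does not modify the flow before $t_2$, so the new flow is still prepared. This proves Proposition~\ref{rods}.

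\section{Estimation of the remainder}\label{s4}

This section proves Proposition~\ref{pert}. The density is rough at the scale of the rods and has no uniform lower bound, and the estimates must depend on neither feature.

\subsection{A linear estimate}

\begin{lemma}\label{lin}
Let $(\rho,u)$ be a smooth solution of the continuity equation with $0<\rho\le M$, $|u|\le M$ and $u=0$ on $\partial\Omega$. If
\[
\rho\,\partial_ty+Ay=\rho G,\qquad y|_{\partial\Omega}=0,\qquad y(0)=0,
\]
then $\|y(t)\|_{W^{1,4}}\le C(M)\|G\|_{L^{48}(0,t;L^q)}$.
\end{lemma}

\begin{proof}
For any $v$ we have $\frac12\int\partial_t\rho\,|v|^2=\int\rho(u\cdot\nabla v)\cdot v$. Hence
\begin{equation}\label{en}
\ddt|\sqrt\rho\,y|_2^2+c\|y\|_{H^1}^2\lesssim|\sqrt\rho\,y|_2^2+|G|_q\,|\rho y|_{9/4}.
\end{equation}

Suppose first that $G=0$ after some instant. Let $E_0$ be the value of $|\sqrt\rho\,y|_2$ at that instant, and let $\tau$ be the elapsed time. Put $v=\partial_ty$. Testing the equation and its time derivative by $v$ gives
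\[
\frac12\ddt\langle Ay,y\rangle+|\sqrt\rho\,v|_2^2=0,\qquad
\frac12\ddt|\sqrt\rho\,v|_2^2+\langle Av,v\rangle=-\int\rho(u\cdot\nabla v)\cdot v .
\]
We multiply these identities by $\tau$ and $\tau^2$ respectively and use \eqref{en}. This yields $\|y\|_{H^1}\lesssim\tau^{-1/2}E_0$ and $|\sqrt\rho\,v|_2\lesssim\tau^{-1}E_0$. Since $Ay=-\rho v$, we also have $\|y\|_{H^2}\lesssim\tau^{-1}E_0$. Therefore
\begin{equation}\label{smoothing}
\|y\|_{W^{1,4}}\lesssim\|y\|_{H^1}^{1/4}\|y\|_{H^2}^{3/4}\lesssim\tau^{-7/8}E_0 .
\end{equation}

Suppose next that $y$ starts from $0$ on an interval of length $\tau$. Let $E^2:=\sup|\sqrt\rho\,y|_2^2+\int\|y\|_{H^1}^2$ on this interval. We have $|\rho y|_{9/4}\lesssim|\sqrt\rho\,y|_2^{5/6}\|y\|_{H^1}^{1/6}$. So \eqref{en} and H\"older's inequality in time give
\[
E\lesssim\tau^{43/48}\|G\|_{L^{48}L^q}.
\]

Finally, split $G$ over the intervals $[t-2\tau_k,t-\tau_k]$, where $\tau_k=2^{-k}t$ and $k\ge1$. By the last bound and \eqref{smoothing}, the $k$-th piece contributes at most $C\tau_k^{1/48}\|G\|_{L^{48}L^q}$ to $\|y(t)\|_{W^{1,4}}$. This is summable.
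\end{proof}

\subsection{Equation for the remainder}

Assume first that $\bar\rho>0$. Let $(\rho,u)$ be the maximal smooth solution of \eqref{ns} with force $F[\bar U]+Ab+g$ which equals $\bar U$ for $t\le t_0$. Set
\[
w:=u-\bar u-b,\quad\sigma:=\rho-\bar\rho,\quad P:=p(\rho),\quad\pi:=P-p(\bar\rho),\quad\bar a:=\partial_t\bar u+\bar u\cdot\nabla\bar u .
\]
Subtracting the two momentum equations gives
\begin{equation}\label{weq}
\rho Dw+Aw+\nabla\pi=\mathcal R:=g-\sigma\bar a-\rho\big(Db+(b+w)\cdot\nabla\bar u\big).
\end{equation}
To describe a shrinking neighborhood of the wall, we introduce
\[
Y(t,x):=5\delta^{-1}e^{\Lambda t}\dist(x,\partial\Omega),\qquad\Lambda:=\sup|\nabla\bar u|+2 .
\]
Thus $\{Y\le5\}\subset\mathcal C$. We work on a time interval on which
\begin{equation}\label{boot}
\rho\le M\ \text{ in }\Omega,\qquad\rho\ge m\ \text{ on }\{Y\le5\},\qquad|w|_\infty+\|w\|_{W^{1,4}}\le1 .
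\end{equation}
We will choose $M\ge2(\sup\bar\rho+1)$, then $m<1/(2K)$, then $\eta_0$, so that these bounds improve strictly. Note that $|u|\le\sup|\bar u|+K+1$ and $|\pi|\le C(M)|\sigma|$.

\subsection{Size of the remainder}

Let $\mathcal X:=|\sigma|_4+\|w\|_{W^{1,4}}$. Constants in this paragraph may depend on $M$. We have $D\sigma+\sigma\dv u=-\dv(\bar\rho(b+w))$, whence
\[
\ddt\int\sigma^4=-3\int\sigma^4\dv u-4\int\sigma^3\dv(\bar\rho(b+w)).
\]
Using $|\sigma|\le M$ and (H2), we find
\begin{equation}\label{sig}
\ddt|\sigma|_4^4\lesssim\mathcal X^4+\|b\|_{W^{1,1}}\lesssim\mathcal X^4+\eta .
\end{equation}

We lift the source terms of \eqref{weq} which carry no factor $\rho$, by setting
\[
z:=A^{-1}(g-\sigma\bar a-\nabla\pi).
\]
Since $L^q\subset W^{-1,4}$, we have $\|z\|_{W^{1,4}}\lesssim|\sigma|_4+\eta$. Moreover,
\begin{align*}
\partial_t\sigma&=-\dv\big(\sigma\bar u+\rho(b+w)\big),\\
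\partial_t\pi&=-\dv\big(\pi\bar u+P(b+w)\big)-(\gamma-1)\big(\pi\dv\bar u+P\dv(b+w)\big).
\end{align*}
By \eqref{dual} and (H2), this gives $|\partial_tz|_q\lesssim\mathcal X+\eta$. The field $y:=w-z$ solves $\rho\,\partial_ty+Ay=\rho G$, where
\[
G:=-\partial_tz-u\cdot\nabla w-Db-(b+w)\cdot\nabla\bar u,\qquad|G|_q\lesssim\mathcal X+\eta .
\]
Lemma~\ref{lin} and \eqref{sig} yield $\mathcal X(t)\lesssim\eta^{1/4}+\|\mathcal X\|_{L^{48}(0,t)}$. Gr\"onwall's lemma, applied to $\mathcal X^{48}$, gives
\begin{equation}\label{small}
\mathcal X\le C(M)\eta^{1/4}.
\end{equation}
This improves the third bound in \eqref{boot}.

\subsection{The density near the wall}

On $\mathcal C$ we have $b=0$ and $|\bar u|\le(\Lambda-2)\dist(\cdot,\partial\Omega)$, so $DY\ge2Y-C|w|_\infty$. By \eqref{small}, for small $\eta$,
\begin{equation}\label{leave}
DY\ge1\qquad\text{on }\{1\le Y\le5\}.
\end{equation}
In particular, no particle enters $\{Y\le5\}$. By Lemma~\ref{reg}(ii), $\rho$ is bounded in $W^{1,6}(\{Y\le2\})$, independently of $\eta$. We interpolate this bound with \eqref{small}. For $\eta$ small, depending on $M$ and $m$, we obtain
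\begin{equation}\label{wall}
|\sigma|\le1/(2K)\qquad\text{on }\{Y\le2\}.
\end{equation}

\subsection{The density away from the wall}

Fix $\vartheta\in C_c^\infty(\Omega)$ equal to $1$ on $\{Y\ge1\}$ for all $t\in[0,T]$. Multiplying \eqref{weq} by $\vartheta$ gives, in $\R^d$,
\[
\partial_t(\vartheta\rho w)+\dv(\vartheta\rho w\otimes u)+A(\vartheta w)+\nabla(\vartheta\pi)=\vartheta\mathcal R+\mathcal R',
\]
where $\mathcal R':=\rho w\,(u\cdot\nabla\vartheta)+[A,\vartheta]w+\pi\nabla\vartheta$. We apply $\Delta^{-1}\dv$, with $\Delta^{-1}$ the Newtonian potential, and use $D\log\rho=-\dv u$. With $\Phi:=\Delta^{-1}\dv(\vartheta\rho w)$, we find on $\{Y>1\}$:
\begin{multline}\label{flux}
D(\nu\log\rho+\Phi)+p(\rho)+\nu\dv b\\
=p(\bar\rho)-\nu\dv\bar u+\Delta^{-1}\dv(\vartheta\mathcal R+\mathcal R')-\sum_{i,j}[\partial_i\partial_j\Delta^{-1},u_i](\vartheta\rho w_j).
\end{multline}

We have $|\Delta^{-1}\dv f|\lesssim If\lesssim|f|_4$. By \eqref{small}, both $\Phi$ and $\Delta^{-1}\dv\mathcal R'$ are bounded by $1$ for small $\eta$. The field $\bar u+w$ is bounded in $C^{1/4}$, and $|b(x)-b(y)|\lesssim\min(K,\eta^{-K}|x-y|)$. Hence the commutator is bounded by
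\[
CM|w|_\infty\int_\Omega\frac{|u(x)-u(y)|}{|x-y|^d}\,dy\le C(M)\,\eta^{1/4}\log(1/\eta),
\]
which is at most $1$ for small $\eta$. Finally, (H3) gives $I\mathcal R\le CM$, with $C$ independent of $M$ and $m$. The right-hand side of \eqref{flux} is thus bounded in absolute value by $C_0M$, with $C_0$ independent of $M$ and $m$.

\paragraph{Upper bound.}
Let $\rho_c:=\max\{\sup\bar\rho+1,(C_0M/c_p)^{1/\gamma}\}$. Follow a particle on a maximal interval where $\rho>\rho_c$. By \eqref{wall} it lies in $\{Y>2\}$, and \eqref{flux} gives
\[
D(\nu\log\rho+\Phi)\le\nu(\dv b)_- .
\]
By (H4), $\rho\le e^{1+2/\nu}\rho_c$. Since $\gamma>1$, we can fix $M$ so large that this is at most $M/2$.

\paragraph{Lower bound.}
A particle of $\{Y\le5\}$ has been in this set at all earlier times, so $b$ vanishes along its past. We have $\rho\ge1/(2K)$ initially, and also on $\{Y\le2\}$. Integrating \eqref{flux} over the last interval spent in $\{Y>2\}$, we get
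\[
\nu\log(2K\rho)\ge-2-T\big(p(M)+C_0M\big).
\]
We fix $m$ so small that this implies $\rho\ge2m$.

\subsection{Continuation and passage to the vacuum}

All the bounds in \eqref{boot} have been improved, so they hold as long as the solution exists. By Lemma~\ref{reg}(i), the solution is bounded in $C^\infty$, with bounds which depend on $b$ and $g$. Its density is then bounded below, and the solution extends to $[0,T]$. This proves Proposition~\ref{pert} when $\bar\rho>0$.

In the general case, we apply this result to the flows $(\bar\rho_\kappa,\bar u)$ of Lemma~\ref{floor}, with $\varrho=1$, with the same $b$ and $g$, and with $2K$ in place of $K$. Neither \eqref{small} nor the bounds of Lemma~\ref{reg}(i) depend on $\kappa$. A subsequence therefore converges in $C^\infty$ to a flow which satisfies \eqref{concl}.

\section{Global controllability}\label{s5}

\subsection{Imitation of an arbitrary force}

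We prove Theorem~\ref{th2} by finitely many modifications of $\bar U$, each of which can be made arbitrarily small for $\dd$.

\paragraph{Step 1: removing the force near the wall.}
Let $\chi_n\in C_c^\infty(\Omega)$ take values in $[0,1]$ and be equal to $1$ on compact sets which exhaust $\Omega$. For large $n$, the field $g:=-(1-\chi_n)F[\bar U]$ vanishes for $t$ near $0$ and near $T$. Both $g$ and $\partial_tg$ are bounded, and tend to $0$ in $L^\infty(L^q)$. By Proposition~\ref{pert} with $b=0$, we may assume that the force of $\bar U$ vanishes near $\partial\Omega$.

\paragraph{Step 2: opening a bubble in $\omega$.}
Fix an open ball $B_0$ with $\bar B_0\subset\omega$. Choose $\tau>0$ and a smooth path $x(t)$ in $B_0$ such that, on $[0,\tau]\cup[T-\tau,T]$, the force is supported in $\omega$ and $x(t)$ is a particle path. Let $v(t):=\bar\rho\,(\dot x-\bar u)$, evaluated at $(t,x(t))$, and let $\xi:=x-x(t)$. We add to the momentum the field with components
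\[
\frac1{d-1}\sum_j\partial_j\big(\chi(\xi/\epsilon)(v_i\xi_j-v_j\xi_i)\big),
\]
where $\chi$ is a cutoff equal to $1$ near $0$. This field is divergence free, equals $v(t)$ near $x(t)$, and vanishes for $t\notin(\tau,T-\tau)$. It is bounded and supported in a ball of radius $O(\epsilon)$. The density is unchanged, the force changes only in $B_0$, and the change is small for $\dd$. We may thus assume that $x(t)$ is a particle path on all of $[0,T]$.

Let $\chi_*\in[0,1]$ vanish exactly on a tiny closed ball centered at $x(0)$ and be equal to $1$ outside twice this ball, with all its positive powers smooth. Set
\[
\sigma(0):=(\chi_*-1)\bar\rho(0)+\beta_*,
\]
where $\beta_*\ge0$ is a bump of comparable radius, placed nearby in the region $\{\chi_*=1\}$, such that $\int\sigma(0)=0$. Let $\sigma(t)$ solve the continuity equation with velocity $\bar u$.

As the radius tends to $0$, $\sigma$ stays bounded and its support shrinks to the path $x(t)$. So $\sigma$ is supported in $B_0$ and is small in $L^\infty(L^s)$. The pair $(\bar\rho+\sigma,\bar u)$ is a flow with connected vacuum, and its force differs from $F[\bar U]$ only in $B_0$. It is prepared, for a suitable short interval $[t_1,t_2]\subset(\tau/2,\tau)$ and a suitable small ball $B\subset B_0$.

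\paragraph{Step 3: removing the force outside $\omega$.}
The force of this flow is the sum of a field supported in $\omega$ and a smooth field $F_1$ with compact support in $[\tau,T-\tau]\times(\Omega\setminus\bar B_0)$. Choose $x_a,x_b,\Sigma,\ell$ as in Section~\ref{s3}, with $\Sigma$ containing the spatial support of $F_1$. This is possible because $\Omega\setminus\{x_b\}$ is connected.

Any $f\in C_c^\infty$ is the difference of the nonnegative functions $f+C\chi$ and $C\chi$, where $\chi$ is a cutoff equal to $1$ on $\supp f$ and $C$ is large. Together with a partition of unity, this gives a finite decomposition
\[
F_1=\sum_i\alpha_i\iota_i,\qquad\iota_i\in\{\pm\ee_1,\dots,\pm\ee_d\},
\]
in which each $\alpha_i$ is as in Proposition~\ref{rods}. We apply that proposition to each term in turn. The result is a flow $U=(\rho,u)$ whose force is supported in $\omega$, and which equals $(\bar\rho+\sigma,\bar u)$ for $t\le\tau/2$.

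\paragraph{Step 4: restoring positivity.}
Let $\rho_\kappa>0$ be given by Lemma~\ref{floor}, applied to $U$ with $\varrho=\bar\rho(0)$. For $t\le\tau/2$ we have $\rho_\kappa=\bar\rho+(1-\kappa)\sigma$. The field
\[
G_\kappa:=F[(\rho_\kappa,u)]-F[U]
\]
tends to $0$ in $C^\infty$, and it is supported in $B_0$ for $t\le\tau/2$.

We apply Proposition~\ref{pert} to $(\rho_\kappa,u)$ with $b=0$ and $g=-\theta(t)G_\kappa$, where $\theta=0$ for $t\le\tau/4$ and $\theta=1$ for $t\ge\tau/2$. The constants do not depend on $\kappa$. For small $\kappa$ we obtain a solution close to $U$, with positive density and with the force $F[U]+(1-\theta)G_\kappa$, which is supported in $\omega$. For $t\le\tau/4$ this solution equals $(\bar\rho+(1-\kappa)\sigma,\bar u)$.

\paragraph{Step 5: restoring the initial state.}
Let $\theta_1(t)\in[0,1-\kappa]$ be equal to $0$ near $t=0$ and to $1-\kappa$ near $t=\tau/4$, with $|\dot\theta_1|\le8/\tau$. On $[0,\tau/4]$ we replace the solution by
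\[
\tilde\rho:=\bar\rho+\theta_1\sigma>0,\qquad\tilde u:=\bar u-\dot\theta_1\,\mathcal B\sigma/\tilde\rho,
\]
where $\mathcal B$ is Bogovski\u{\i}'s operator on $B_0$. The continuity equation holds, because $\partial_t\tilde\rho+\dv(\tilde\rho\bar u)=\dot\theta_1\sigma$. The force changes only in $B_0$. The density and the momentum change by $O(\sup_t|\sigma|_s)$ in $L^s$, which was made small in Step 2. The solution now starts from $\bar U(0)$, and Theorem~\ref{th2} is proved.

\subsection{Connecting two states}

We now prove Theorem~\ref{th1}. By density, we may assume that $(\rho_1,u_1)$ is smooth, with $\rho_1>0$, and that $\rho_1$ is constant and $u_1$ vanishes near $\partial\Omega$. This state is compatible.

Let $(\rho^a,u^a)$ be the unforced solution starting from $(\rho_0,u_0)$ at time $0$. Let $(\rho^b,u^b)$ be the unforced solution starting from $(\rho_1,u_1)$ at time $T-\tau$, where $\tau$ is so small that it exists up to $T$ and is within $\varepsilon/2$ of $(\rho_1,u_1)$ at that time. We keep these solutions near $t=0$ and near $t=T$ respectively. We extend their velocities smoothly to $[0,T]$, with zero boundary values, and their densities by the continuity equation.

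The two densities have the same mass. Hence there is a smooth field $v(t,x)$, vanishing on $\partial\Omega$, with $\dv v=\rho^a-\rho^b$. Let $\theta(t)\in[0,1]$ be equal to $1$ near $0$ and to $0$ near $T$. Define
\[
\bar\rho:=\theta\rho^a+(1-\theta)\rho^b,\qquad\bar\rho\bar u:=\theta\rho^au^a+(1-\theta)\rho^bu^b-\dot\theta v .
\]
This is a flow with positive density, whose force vanishes near $t=0$ and near $t=T$. Theorem~\ref{th2}, applied with $\varepsilon/2$, concludes the proof.

\section*{Perspectives}

The following questions are left open.
\begin{itemize}
\item The channels survive in the final density, so we do not approximate it in $L^\infty$. Exact controllability from a small set $\omega$ would require removing them, as well as a local result which goes beyond \cite{EGG}.
\item The assumption $\gamma>1$ is essential in our upper bound on the density. The isothermal case needs another argument.
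\item Section~\ref{s2} uses the fact that the viscosity does not vanish with the density. The method does not apply to degenerate viscosities. For a heat-conducting gas, one would also have to control the heat produced in the channels.
\end{itemize}

\appendix
\section{Regularity estimates without a lower bound on the density}\label{app}

\begin{lemma}\label{reg}
Let $(\rho,u)$ be a smooth solution of \eqref{ns} on $[0,T']\subset[0,T]$, with $\rho>0$ and $\rho+|u|\le M$. Let $P=p(\rho)$.
\begin{itemize}
\item[(i)] If $|\nabla u|_4\le M$ and $F$ is bounded in $C^\infty$, then $(\rho,P,u)$ is bounded in $C^\infty$.
\item[(ii)] Assume \eqref{leave}. Assume that on $\{Y\le5\}$ one has $\rho\ge m$, $|F|+|\partial_tF|\le M$ and $\|\nabla u(t)\|_{L^4}\le M$. Then $\rho(t)$ is bounded in $W^{1,6}(\{Y\le2\})$.
\end{itemize}
The bounds depend on the stated quantities and on the derivatives of $(\rho,P,u)$ at $t=0$. They depend neither on $T'$ nor on $\inf_\Omega\rho$.
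\end{lemma}

\begin{proof}
\textbf{Material derivatives.} Let $u_j:=D^ju$, which vanishes on $\partial\Omega$, and let $\mathcal Df:=Df+f\dv u$. We write $*$ for bilinear expressions with constant coefficients. Direct computations give
\[
\mathcal D(\rho f)=\rho Df,\quad\mathcal D(Af)=ADf+\dv(\nabla u*\nabla f),\quad\mathcal D\dv H=\dv(DH+\nabla u*H).
\]
Applying $\mathcal D^j$ to the momentum equation, we get
\begin{equation}\tag{$E_j$}
\rho u_{j+1}+Au_j=\dv H_j+K_j,
\end{equation}
where $K_j=\mathcal D^jF$, $H_0=-P\,\mathrm{Id}$ and $H_{j+1}=DH_j+\nabla u*H_j+\nabla u*\nabla u_j$.

We have $DP=-\gamma P\dv u$ and $D\nabla u_i=\nabla u_{i+1}+\nabla u*\nabla u_i$. By induction, $H_j$ and $K_j$ are polynomials in $P$, the derivatives of $F$, and the $u_i$ and $\nabla u_i$ with $i<j$. They have two further properties.
\begin{itemize}
\item In each monomial, the factors $\nabla u_{i_1},\dots,\nabla u_{i_n}$ satisfy $\sum_l(i_l+1)\le j+1$.
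\item For $j\ge2$, $u_{j-1}$ and $\nabla u_{j-1}$ occur linearly. In case (i) their coefficients are $O(1+|\nabla u|)$.
\end{itemize}
In particular, $H_1=\nabla u*\nabla u+P*\nabla u$ and $K_1=\partial_tF+\dv(F\otimes u)$.

\medskip\noindent
\textbf{Bound on the acceleration.} In case (i), let $\chi=\varphi=1$. In case (ii), let $\chi$ be a smooth function of $Y$, equal to $1$ for $Y\le4$ and supported in $\{Y<5\}$. Let $\varphi=e^{-1/(3-Y)}$ for $Y<3$, and $\varphi=0$ elsewhere.

We test $(E_1)$ by $\chi^4u_1$. Since $H_1$ is bounded in $L^2$ on the support of $\chi$,
\[
\ddt\int\chi^4\rho|u_1|^2+c\|\chi^2u_1\|_{H^1}^2\le C+C\int\chi^2|u_1|^2 .
\]
The last integral comes from the derivatives of $\chi$, and it is absent in case (i). In case (ii), testing $(E_0)$ by $\chi^2u_1$ gives $m\int\chi^2|u_1|^2\lesssim\|\chi^2u_1\|_{H^1}$, so this integral is absorbed. In both cases $\chi^2\sqrt\rho\,u_1$ is bounded in $L^\infty(L^2)$, and
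\[
k(t):=1+|\chi^2u_1|_6\quad\text{is bounded in }L^2(0,T').
\]

\medskip\noindent
\textbf{Bound on the gradient of the density.} Let $N:=e+|\varphi\nabla\rho|_6+|\varphi\nabla P|_6$. We split $u=z+v$, with $z:=-A^{-1}\nabla P$. Since $Av=F-\rho u_1$, the norm of $v$ in $W^{2,6}(\{\varphi>0\})$ is $O(k)$. Moreover $\|z\|_{W^{1,6}}\lesssim1$, hence $\|\varphi z\|_{W^{2,6}}\lesssim N$. So $\varphi\nabla z$ has norm $O(N)$ in $C^{1/2}$.

Let $x$ be a point where $\varphi(x)>0$. We compare $\varphi\nabla z$ at $x$ with its mean over $\Omega\cap B(x,r)$, where $r=(\varphi(x)/N)^2$, and we use the $BMO$ bound on $\nabla z$. This gives $|\nabla z(x)|\lesssim\log(N/\varphi(x))$. Therefore
\[
|\nabla u|\lesssim k+\log N+\log(1/\varphi),\qquad|\varphi\nabla^2u|_6\lesssim k+N .
\]
Differentiating the transport equations, we get, for $f\in\{\rho,P\}$,
\[
\ddt\int\varphi^6|\nabla f|^6\le\int\Big(C|\nabla u|+6\frac{D\varphi}\varphi\Big)\varphi^6|\nabla f|^6+C(k+N)N^5 .
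\]
In case (ii), \eqref{leave} gives $D\varphi/\varphi\le-(3-Y)^{-2}$ for $1\le Y<3$. This absorbs $C\log(1/\varphi)=C/(3-Y)$, up to a constant. For $Y\le1$ both terms are bounded. In both cases we obtain $\dot N\lesssim(k+\log N)N$, so $N$ is bounded. This proves (ii).

In case (i), we now know that $\rho$ and $P$ are bounded in $L^\infty(W^{1,6})$ and that $\nabla u$ is bounded in $L^2(L^\infty)$. By $(E_0)$, $u$ is bounded in $L^\infty(H^2)$.

\medskip\noindent
\textbf{Higher material derivatives.} We show by induction on $j$ that $u_i$ is bounded in $L^\infty(W^{2,6})$ for $i<j$, and that $u_j$ is bounded in $L^\infty(H^2)$. This holds for $j=0$. Assume it for some $j$, and let $\mathcal E:=|\sqrt\rho\,u_{j+2}|_2$.

A monomial of $H_{j+1}$, $K_{j+1}$, $H_{j+2}$ or $K_{j+2}$ contains at most three factors $\nabla u_j$, each bounded in $L^6$. So $H_{j+1}$ and $K_{j+1}$ are bounded in $L^2$, and $(E_{j+1})$ gives $\|u_{j+1}\|_{H^1}\lesssim1+\mathcal E$. It follows that
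\[
|H_{j+2}|_2+|K_{j+2}|_2\lesssim(1+|\nabla u|_\infty)(1+\mathcal E).
\]
Testing $(E_{j+2})$ by $u_{j+2}$ yields $\ddt\mathcal E^2\lesssim(1+|\nabla u|_\infty^2)(1+\mathcal E^2)$. Hence $\mathcal E$ is bounded, and $u_{j+1}$ is bounded in $L^\infty(L^6)$. Now $(E_j)$ bounds $u_j$ in $L^\infty(W^{2,6})$, and then $(E_{j+1})$ bounds $u_{j+1}$ in $L^\infty(H^2)$.

\medskip\noindent
\textbf{Higher space derivatives.} Assume, for some $n\ge1$, that $\rho$ and $P$ are bounded in $L^\infty(W^{n,6})$ and that every $u_j$ is bounded in $L^\infty(W^{n+1,6})$. By $(E_0)$,
\[
\|u\|_{W^{n+2,6}}\lesssim1+\|P\|_{W^{n+1,6}} .
\]
Since $W^{n,6}$ is an algebra, the transport equations give
\[
\ddt\|(\rho,P)\|_{W^{n+1,6}}\lesssim\|(\rho,P)\|_{W^{n+1,6}}+\|u\|_{W^{n+2,6}} .
\]
So $\rho$ and $P$ are bounded in $L^\infty(W^{n+1,6})$. The equations $(E_0),(E_1),\dots$ then bound $u_0,u_1,\dots$ successively in $L^\infty(W^{n+2,6})$. This completes the induction on $n$. Time derivatives are recovered from $\partial_t=D-u\cdot\nabla$, which proves (i).
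\end{proof}

\end{document}
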